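\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[a4paper, hmargin=2.5cm, vmargin={3cm, 3cm}]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\renewcommand{\phi}{\varphi}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\bC}{\mathbb C}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bB}{\mathbb B}
\newcommand{\bD}{\overline{\mathbb D}}
\newcommand{\cT}{\mathcal T}
\newcommand{\cC}{\mathcal C}
\newcommand{\dd}{{\rm d}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\inter}{\operatorname{int}}

\begin{document}

\title{Universal holomorphic flows\\ and translation-invariant measures on entire functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that translation-invariant random entire functions can be produced by an ordinary differential equation, and that one equation serves all free actions at once. There is a complete holomorphic vector field on $\bC^4$ whose flow, in complex time, contains an isomorphic copy of every free probability-preserving action of the plane. Such a field also exists on a Stein threefold, and does not exist on any complex surface. The construction extends to actions of $\bC^d$.

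We also prove that an invariant probability measure of a holomorphic flow on a Stein manifold, outside the fixed points, is always singular with respect to the volume.
\end{abstract}

\section{Introduction and main results}

Answering a question of Mackey, Weiss~\cite{Weiss} proved that every free probability-preserving action of $\bC$ carries a measurable function which is entire and non-constant along almost every orbit. Thus there are translation-invariant probability measures on the space of entire functions that give no mass to the constants; we call them \emph{non-trivial}. Buhovsky, Gl\"ucksam, Logunov and Sodin~\cite{BGLS} found, up to an $\e$ in the exponent, how fast the corresponding functions must grow. Gl\"ucksam~\cite{Gl} obtained their upper bound for every free action, Gl\"ucksam and Weiss~\cite{GW} extended Weiss' theorem to $\bC^d$, and Slutsky, Sodin and Wennman~\cite{SSW} developed its Borel counterpart.

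In these works the phase space is an abstract measurable space, a solenoid, or an infinite-dimensional space of functions. Here we ask whether the same phenomenon occurs in finite-dimensional complex analysis. \emph{Can the solution of an autonomous system $p'(t)=V(p(t))$, $t\in\bC$, with an entire map $V\colon\bC^n\to\bC^n$ and a random initial value, be non-constant and have a translation-invariant distribution?} By Liouville's theorem, a compact invariant set of such a system consists of fixed points, so the usual source of invariant measures is absent.

\subsection{}
Let $\phi=(\phi_t)_{t\in\bC^d}$ be a holomorphic action of $\bC^d$ on a complex manifold $X$. For $d=1$ we call it a \emph{holomorphic flow}; this is the same as a complete holomorphic vector field.

We say that $\phi$ is \emph{universal} if for every free probability-preserving Borel action of $\bC^d$ on a standard probability space $(\Omega,\mathbb P)$ there are an invariant Borel set $\Omega_0$ of full measure and an injective Borel map $\pi\colon\Omega_0\to X$ such that
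\[
\pi(t\omega)=\phi_t(\pi(\omega)),\qquad t\in\bC^d,\ \omega\in\Omega_0 .
\]
Then $\pi_*\mathbb P$ is $\phi$-invariant, and with this measure $\phi$ is isomorphic to the given action. Neither ergodicity nor any bound on the entropy is assumed.

\begin{theorem}\label{thm1} Let $d\ge1$.

\smallskip\noindent{\rm (A)} There exists a universal holomorphic action of $\bC^d$ on $\bC^{d+3}$. It is free and preserves the volume.

\smallskip\noindent{\rm (B)} There exists a universal free holomorphic action of $\bC^d$ on a connected Stein manifold of dimension $d+2$.
\end{theorem}

\subsubsection{}
By Fubini's theorem, for almost every linear form $\ell$ on $\bC^{d+3}$ the entire function $t\mapsto\ell(\pi(t\omega))$ is non-constant for a.e.\ $\omega$. So Theorem~1A contains the existence of measurable entire functions proved in~\cite{Weiss,GW}. It adds that these functions can be taken, for all actions simultaneously, from the solutions of one system of differential equations. For instance, the planar Poisson process is an equivariant function of a stationary solution of a system of four equations.

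Holomorphic flows on Stein manifolds have been studied mostly from the viewpoint of classification. Suzuki~\cite{Suzuki} classified the flows on $\bC^2$ with proper orbits, and Brunella~\cite{Brunella} classified the complete polynomial fields on $\bC^2$; see also~\cite{Forst}. We know of no earlier example of a holomorphic flow on a Stein manifold with even one invariant probability measure not carried by the fixed points. In real dynamics, a classical universality result is that of Lind and Thouvenot~\cite{LT} for hyperbolic toral automorphisms. There, as on any compact manifold, only systems of bounded entropy can be realized.

\subsubsection{}
The action in Theorem~1A is a limit of conjugates of translations, in the spirit of Anosov and Katok~\cite{AK}. The conjugacies are built from polynomial shears, a standard tool since~\cite{RR,AL}. As in~\cite{Weiss,BGLS}, a typical orbit is a hierarchy of cubes separated by thin corridors.

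The new difficulty is that many pieces of orbits have to be packed densely into one orbit, while the flow stays complete and is almost unchanged on a large ball. We do this by folding the space of orbits along a plane polynomial curve with multiple points (Lemma~\ref{lemma-main}). This is possible when certain polynomial hulls are small, and the main point is to find a condition on the hulls that can be restored after each folding.

\subsection{}
For flows, the dimension in Theorem~1B cannot be lowered, even if the manifold is not required to be Stein.

\begin{theorem}\label{thm2}
Let $\phi$ be a holomorphic flow on a complex surface. Then each map $\phi_t$ has zero entropy with respect to each of its invariant probability measures.
\end{theorem}

A non-zero translation of the Poisson process has positive entropy. Hence \emph{the least dimension of a complex manifold with a universal holomorphic flow is three}. In Theorem~\ref{thm2} the surface may be non-compact and the derivative of $\phi_t$ need not satisfy any integrability condition, so Lyapunov exponents are not available.

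\subsection{}
The next theorem shows that the measures given by Theorem~\ref{thm1} cannot be made absolutely continuous. It also restricts all non-trivial measures on entire functions: none of them is obtained by choosing finitely many holomorphic parameters with a joint density.

\begin{theorem}\label{thm3}\mbox{}

\smallskip\noindent{\rm (A)} Let $\la$ be a non-trivial translation-invariant probability measure on the entire functions of one variable. Let $U$ be a complex manifold of dimension $n$, let $F$ be holomorphic on $U\times\bC$, and let $\mu$ be a finite measure on $U$ whose image under $w\mapsto F(w,\cdot)$ is absolutely continuous with respect to $\la$. Then $\mu$ is carried by a set of Hausdorff dimension at most $2n-2$.

\smallskip\noindent{\rm (B)} Let $\mu$ be an invariant probability measure of a holomorphic flow on a Stein manifold of dimension $n$. If $\mu$ gives no mass to the set of fixed points, then it is carried by a set of Hausdorff dimension at most $2n-2$.
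\end{theorem}

\subsection{}
We leave open whether $\bC^3$ itself carries a universal flow, and whether a flow on a Stein surface can have an invariant probability measure off its fixed points. Our construction gives no useful bound on the growth of the orbits.

Throughout, $\|z\|$ is the maximum of the absolute values of the real coordinates of $z$, and $Q(r)=\{\|z\|\le r\}$. We denote by $\bB_r$ the closed Euclidean ball of radius $r$ centered at the origin, by $\bD$ the closed unit disk, and by $A$ the area. We write $a\lesssim b$ for $a=O(b)$. Theorems~\ref{thm2} and~\ref{thm3} are proved in Sections~2 and~3. The proof of Theorem~\ref{thm1} occupies Sections~4--6 and does not depend on them.

\section{Proof of Theorem~2}

The maps $\phi_t$ are the identity on the set of fixed points of the flow. We remove this set and assume that the flow on the surface $X$ has no fixed points.

\subsection{A covering lemma}

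\begin{lemma}\label{lemma-cover}
Let $\chi$ be a smooth real function on $X$ with compact support, let $K\subset X$ be compact, and let $\e>0$. There is $C$ such that, for every $L\ge2$, the set $K$ can be covered by at most $L^C$ sets, on each of which all the functions $\chi\circ\phi_t$, $|t|\le L$, have oscillation at most $\e$.
\end{lemma}

We first deduce the theorem. After rescaling the time and passing to an ergodic component, suppose that $\phi_1$ has an ergodic measure $\mu$ of positive entropy. By Sinai's factor theorem, there is a set $Z$, $0<\mu(Z)<1$, such that the variables $\mathbf 1_Z\circ\phi_j$, $j\ge1$, are independent. Call $(\mathbf 1_Z(\phi_jp))_{1\le j\le L}$ the name of $p$. Fix $\beta>0$ so small that the probability that the name lies in a given Hamming ball of radius $2\beta L$ is at most $e^{-cL}$, with $c>0$.

Take $\chi$ with $\int|\chi-\mathbf 1_Z|\,\dd\mu<\beta/100$, and a compact set $K$ with $\mu(K)>\frac34$. By Markov's inequality, on a subset of $K$ of measure at least $\frac12$ we have $|\chi-\mathbf 1_Z|(\phi_jp)\le\frac14$ for all but $\beta L$ indices $j\le L$. Apply the lemma with $\e=\frac14$. If two points of this subset lie in the same element of the cover, their names differ in at most $2\beta L$ places. Hence $\frac12\le L^Ce^{-cL}$, which is false for large $L$. \hfill$\Box$

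\subsection{Proof of Lemma~\ref{lemma-cover}}

\subsubsection{Flow boxes}
Each point of $X$ is the center of a holomorphically embedded square $D\cong\inter Q(7)$ such that, for some $r\in(0,1)$, the map $(z,w)\mapsto\phi_z(w)$ is biholomorphic from $\{|z|<r\}\times D$ onto an open set.

Using a partition of unity and intersecting the resulting covers, we may assume that $\chi$ is supported in the part $U'=\{|z|<r',\ \|w'\|<5\}$ of one such box, built over a square $D'$. We equip $U'$ with the Euclidean metric of the coordinates $(z,w')$. The function $\chi(\phi_tp)$ is Lipschitz in $t$, uniformly in $p$. So, instead of $K$, it suffices to cover the subset $Q(1)$ of one square $D$.

\subsubsection{An area bound}
Let $m_t$ be the pull-back of the Euclidean area in $U'$ under the map $w\mapsto\phi_t(w)$. We regard it as a measure on $Q(5)\subset D$ that vanishes where $\phi_t(w)\notin U'$. Put $m=\int_{|t|\le L+1}m_t\,\dd A(t)$. We claim that
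\begin{equation}\label{eq-area}
m(Q(5))\lesssim L^6 .
\end{equation}

Consider the closed smooth complex curve
\[
\cC=\{(w,T,w')\in D\times\bC\times D'\colon \phi_T(w)=w'\},
\]
and denote by $\dd A_w$, $\dd A_T$, $\dd A_{w'}$ the pull-backs of the area under its three projections. If two distinct points of $\cC$ have the same $w$, or the same $w'$, then their values of $T$ differ by at least $\min(r,r')$. Therefore
\begin{equation}\label{eq-mult}
\int_{\cC\cap\{|T|\le L\}}(\dd A_w+\dd A_{w'})\lesssim L^2 .
\end{equation}
Let $\eta=\eta_0(w)\eta_0(w')$, where $\eta_0\ge0$ is smooth, equals $1$ on $Q(5)$ and vanishes outside $Q(6)$. Put $g(T)=(1-|T|^2/L^2)_+$ and $I=\int_\cC\eta^2g\,\dd A_T<\infty$. Take a smooth function $\theta$ that vanishes near $0$ and equals $1$ on $[1,\infty)$, and let $\alpha=-\theta(|T|)\,g^2\,\dd\arg T$. Then $|\alpha|\lesssim g|\dd T|$. We have $\dd\alpha=4L^{-2}g\,\dd A_T$ for $|T|\ge1$, and $\dd\alpha=O(1)\,\dd A_T$ for $|T|\le1$.

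The form $\eta^2\alpha$ has compact support on $\cC$, so $\int_\cC\dd(\eta^2\alpha)=0$. By the Cauchy--Schwarz inequality and~\eqref{eq-mult},
\[
L^{-2}I\lesssim1+\int_\cC\eta g\,|\dd\eta|\,|\dd T|\lesssim1+L\sqrt I ,
\]
whence $I\lesssim L^6$. Since
\[
m_t(Q(5))\le\int_{\cC\cap\{|T-t|<1\}}\eta^2(\dd A_T+\dd A_{w'}),
\]
this bound and~\eqref{eq-mult}, used with $4L$ in place of $L$, give~\eqref{eq-area}.

\subsubsection{Squares and frames}
Fix a small $\kappa>0$. Cut $Q(5)$ by $O(L^6)$ vertical lines into strips of $m$-measure at most $\kappa$, and do the same with horizontal lines; include the axes among the lines. Let $Y$ be the set of their intersection points. A rectangle in $Q(5)$ with sides parallel to the axes that misses $Y$ lies in one strip. Hence a \emph{frame} $\{a<\|w-y\|<b\}\subset Q(5)$ that misses $Y$ has measure at most $4\kappa$.

For $y\in Y\cap Q(2)$, let $0=d_0<d_1<\ldots<d_M=4$ be the list consisting of $4$ and of the distances $\|y'-y\|<4$, $y'\in Y$. Consider the following connected sets $G$ and their enlargements $G^+$:
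\begin{itemize}
\item the square $\{\|w-y\|<d_1/4\}$, enlarged to its double;
\item the non-empty frames $\{4d_j<\|w-y\|<d_{j+1}/4\}$, $j\ge1$, enlarged to the frames $\{2d_j<\|w-y\|<d_{j+1}/2\}$;
\item for $j\ge1$, those squares of a grid of mesh $d_j/8$ which meet $Q(1)\cap\{\|w-y\|\le4d_j\}$ and whose doubles miss $Y$, enlarged to their doubles.
\end{itemize}
The number of these sets is polynomial in $L$, and $m(G^+)\le4\kappa$ for each of them.

They cover $Q(1)$. Indeed, take $w\in Q(1)$ and a point $y\in Y$ nearest to it; then $\|w-y\|\le1$. If $d_j/4\le\|w-y\|\le4d_j$ for some $j\ge1$, then $w$ lies in a set of the third kind, because the double of the grid square containing $w$ is within $3d_j/16$ of $w$. Otherwise $w$ lies in a set of one of the first two kinds.

\subsubsection{Small area yields small oscillation}
The argument here is the familiar one from compactness theorems for holomorphic curves~\cite{Gromov}. Fix $\rho\in(0,1)$ so small that the $3\rho$-neighbourhood of the support of $\chi$ lies in $U'$, and take $\kappa=c\rho^4$ with a small numerical constant $c$.

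Given $G$ and $|t|\le L$, there is $t'$ with $|t'-t|\le\rho$ and $m_{t'}(G^+)\le2c\rho^2$. Put $f=\phi_{t'}|_D$. By the length--area principle, each of the one or two frames that make up $G^+\setminus G$ contains a concentric square contour whose image has length less than $\rho$ inside $U'$.

Let $w\in G$, and suppose that $f(w)$ is in the support of $\chi$. Then the ball of radius $\rho$ about $f(w)$ meets the image of one of the contours. Otherwise $f(G^+)$ would contain a closed analytic curve in this ball through its center, and such a curve has area at least $\pi\rho^2$. So the whole image of that contour is within $2\rho$ of $f(w)$.

Thus $\chi(f(G))$ lies in the union of $\{0\}$ and two intervals of length $O(\rho)$. Since $G$ is connected, the oscillation of $\chi\circ\phi_{t'}$ on $G$ is $O(\rho)$, and so is that of $\chi\circ\phi_t$. It remains to take $\rho$ small. \hfill$\Box$

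\section{Proof of Theorem~3}

We consider the distances from the origin to several sets of the form $\{|F|\ge R\}$. Translation invariance forces the joint distribution of these distances to be spread out, while plurisubharmonicity makes them regular functions of the parameter.

\subsection{A lemma on distance functions}

\begin{lemma}\label{lemma-dist}
Let $E_1,\ldots,E_m\subset\bC$ be non-empty closed sets, let $0<\e<10^{-3}$, and let $0<\rho_j\le\e\rho_{j+1}$ for $j<m$. Then the set
\[
\{t\colon|\dist(t,E_j)-\rho_j|\le4\e\rho_j,\ 1\le j\le m\}
\]
has relative area at most $(C_0\e)^m$ in each square of side $\rho_m$. Here $C_0$ is a numerical constant.
\end{lemma}

\noindent\emph{Proof.} Write $\rho=\rho_m$ and $H=\{t\colon|\dist(t,E_m)-\rho|\le10\e\rho\}$. For each eighth root of unity $e$, let $H_e$ be the set of those $t\in H$ for which the direction to some nearest point of $E_m$ is within $\pi/8$ of $e$. For $t\in H_e$ and $0<h\le\rho/2$, the law of cosines gives $\dist(t+he,E_m)\le\dist(t,E_m)-h/2$. So a segment of length $\rho/2$ parallel to $e$ meets $H_e$ in a set of diameter at most $40\e\rho$. By Fubini's theorem, $H$ has area $O(\e\rho^2)$ in each square of side $3\rho$.

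This settles the case $m=1$. For $m>1$, take a grid of mesh $\rho_{m-1}$. Its squares that meet our set lie in $H$, and we apply the induction hypothesis in each of them. \hfill$\Box$

\subsection{Proof of Theorem~3A}

\subsubsection{}
We work in a chart. By the Vitali covering lemma, outside a set of dimension at most $2n-2$ every point $w$ satisfies $\mu(w+\bB_\delta)=O(\delta^{2n-2+\alpha})$ with some $\alpha=\alpha(w)>0$. Suppose that the theorem fails. After restricting $\mu$ to a subset, normalizing and rescaling, we may assume that
\begin{itemize}
\item $\mu$ is a probability measure on $\bB_1$, and $F$ is holomorphic near $\bB_{10}\times\bC$;
\item $\mu(w+\bB_\delta)\lesssim\delta^{2n-2+\alpha}$ for all $w$ and $\delta$, with a fixed $\alpha>0$;
\item the image of $\mu$ is at most a constant multiple of $\la$.
\end{itemize}

Let $\psi\le0$ be subharmonic in the interior of $\bB_{10}$, with $\max_{\bB_1}\psi=-M$. By the mean value inequality, the $L^1$-norm of $\psi$ on $\bB_5$ is $O(M)$, and then so is its Riesz mass on $\bB_3$. Let $\psi_\delta$ be the convolution of $\psi$ with a radial mollifier at scale $\delta\le1$. The difference $\psi_\delta-\psi$ is the convolution of the Riesz measure with a non-negative kernel which is supported in $\bB_\delta$ and is $O(|w|^{2-2n-\alpha/2})$. Hence
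\begin{equation}\label{eq-pot}
\int|\psi_\delta-\psi|\,\dd\mu\lesssim M\delta^{\alpha/2},\qquad
\int|\psi|\,\dd\mu\lesssim M,\qquad
\max_{\bB_1}|\nabla\psi_\delta|\lesssim M\delta^{-2n-1}.
\end{equation}

\subsubsection{}
Let $R(M)$ be the maximum of $|F|$ on $\bB_1\times e^M\bD$. For large $M$ it is strictly increasing, and it tends to infinity. Put
\[
r_M(w)=\dist\bigl(0,\{t\colon|F(w,t)|\ge R(M)\}\bigr).
\]
The set $\{|F|<R(M)\}$ over the interior of $\bB_{10}$ is pseudoconvex. So, for large $M$, the function $-\log r_M$ is plurisubharmonic there by Hartogs' theorem. It is non-positive, and its maximum on $\bB_1$ is $-M$.

Put $p=2n\bigl(2+6(2n+1)/\alpha\bigr)$ and fix an integer $m>p$. Let $M_j=b^jM$, $1\le j\le m$, and let $\e=1/M$, $\delta=M^{-6/\alpha}$. If the constant $b=b(m)$ is large, then by~\eqref{eq-pot}, for all large $M$, there is a set $G\subset\bB_1$ with $\mu(G)\ge\frac12$ on which
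\[
M_j\le\log r_{M_j}\le\tfrac12bM_j
\quad\text{and}\quad
|\log r_{M_j}-(\log r_{M_j})_\delta|\le\e,\qquad1\le j\le m .
\]
By the gradient bound, $G$ splits into $O(M^p)$ parts on each of which every $\log r_{M_j}$ has oscillation at most $3\e$. On one such part, $|r_{M_j}-\rho_j|\le4\e\rho_j$, where $\rho_j$ are the values at one of its points. Moreover, $\rho_{j+1}\ge\rho_j^2\ge\rho_j/\e$.

Apply Lemma~\ref{lemma-dist} to the sets $E_j=\{|f|\ge R(M_j)\}$, and integrate with respect to $\dd\la(f)$. Since $\la$ is translation-invariant,
\[
\la\{f\colon|\dist(0,E_j)-\rho_j|\le4\e\rho_j,\ 1\le j\le m\}\le(C_0\e)^m .
\]
So each part has $\mu$-measure $O(M^{-m})$, and $\frac12\lesssim M^{p-m}$. This is false for large $M$. \hfill$\Box$

\subsection{Proof of Theorem~3B}
Take countably many holomorphic functions that separate the points of the manifold. For each such function $f$, let $X_f$ be the invariant open set of points $p$ for which $t\mapsto f(\phi_tp)$ is non-constant. These sets cover all non-fixed points. If $\mu(X_f)>0$, then the normalized image of $\mu|_{X_f}$ is a non-trivial translation-invariant measure on entire functions, and part~(A) applies with $F(p,t)=f(\phi_tp)$. \hfill$\Box$

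\section{Folding along a polynomial curve}

\subsection{Polynomial hulls}
We denote by $\widehat K$ the polynomial hull of a compact set $K$, and by $K^{+\delta}$ its closed $\delta$-neighbourhood. A polynomially convex compact set has arbitrarily small polynomially convex compact neighbourhoods. We will also use the following standard facts; see~\cite{Stout}.

\smallskip\noindent(H1) \emph{The Oka--Weil theorem.} A function holomorphic near $\widehat K$ is a uniform limit of polynomials on $\widehat K$.

\smallskip\noindent(H2) Let $K_1,\ldots,K_n$ be disjoint compact sets with polynomially convex union. If the sets $K_j'\subset K_j$ are polynomially convex or empty, then $\bigcup K_j'$ is polynomially convex. (Apply (H1) to a polynomial times the indicator function of a neighbourhood of $K_j$.)

\smallskip\noindent(H3) \emph{Rossi's local maximum principle.} For every open set $U$, the set $\widehat K\cap U$ lies in the hull of $(K\cap U)\cup(\widehat K\cap\partial U)$.

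\smallskip
We call a finite family of cubes in $\bC^d$ \emph{separated} if the cubes are disjoint and their union is polynomially convex. If $r<\ell$, any finite family of cubes $a+Q(r)$ with distinct centers in one coset of $2\ell\,\bZ^{2d}$ is separated. This follows from (H2), since products of polynomially convex planar sets are polynomially convex.

For $Z\subset\bC^n\times\bC^k$ and $y\in\bC^k$, we write $Z_y=\{v\colon(v,y)\in Z\}$.

\begin{lemma}\label{lemma-hull}
Let $\gamma\colon\bC\to\bC^2$ be a polynomial map, injective outside a finite set. Let $E\subset\bC^n\times\bC$ be compact and polynomially convex, and let $Y\subset\bC^n\times\gamma(\Sigma)$ be compact, where $\Sigma$ is finite. Put
\[
Z=\{(v,\gamma(s))\colon(v,s)\in E\}\cup Y .
\]
Then $(\widehat Z)_y=\widehat{Z_y}$ for every $y\in\bC^2$.
\end{lemma}

\noindent\emph{Proof.} The inclusion $\supset$ is obvious. The set $\Gamma=\gamma(\bC)$ is an algebraic curve, so $\widehat Z\subset\bC^n\times\Gamma$. The ring $\bC[s]$ is a finitely generated module over $\bC[\gamma_1,\gamma_2]$, and the two rings have the same field of fractions. Taking a common denominator, we get a polynomial $\kappa(y)$, not identically zero on $\Gamma$, such that $\kappa(\gamma(s))\,\bC[s]\subset\bC[\gamma_1,\gamma_2]$. We may assume that $\kappa$ vanishes on $\gamma(\Sigma)$.

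Let $(v,\gamma(s))\in\widehat Z$ and $\kappa(\gamma(s))\ne0$. For every polynomial $P$ and every $k$, the function $\kappa(\gamma(s))P(v,s)^k$ is a polynomial in $(v,\gamma(s))$, and it vanishes on $Y$. Therefore
\[
|\kappa(\gamma(s))|\,|P(v,s)|^k\le\max_Z|\kappa|\cdot\max_E|P|^k .
\]
Letting $k\to\infty$, we get $(v,s)\in E$. Thus $\widehat Z$ and $Z$ coincide over all but finitely many points $y$.

Let $y$ be one of the remaining points, and let $U_\delta=\bC^n\times\{y'\colon|y'-y|<\delta\}$. For small $\delta$ we have $\widehat Z\cap\partial U_\delta\subset Z$. By (H3), $\widehat Z\cap U_\delta$ lies in the hull of $Z\cap\overline{U_\delta}$. It remains to let $\delta\to0$. \hfill$\Box$

\subsection{Confined sets}
We write the points of $\bC^{d+2}$ as $(z,s,w)$, $z\in\bC^d$. For a compact set $K\subset\bC^{d+2}$ and a polynomial $c$ of one variable, put
\[
K[c]=\{(z,s,c(s)w)\colon(z,s,w)\in K\}.
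\]
Let $J\subset\bC$ be compact. We say that $K$ is \emph{$(J,L,m)$-confined} if, for every non-zero polynomial $c$ of degree at most $m$, every point of $\widehat{K[c]}$ with $s\in J$ satisfies $\|z\|<L$. A polynomial map sends the hull of a set into the hull of its image, so the hull of a confined set is confined.

\begin{lemma}\label{lemma-stable}
If $K$ is $(J,L,m)$-confined, then $K^{+\delta}$ is $(J^{+\delta},L,m)$-confined for all small $\delta>0$.
\end{lemma}

\noindent\emph{Proof.} It is enough to consider polynomials $c$ whose coefficient vector has norm one. If the lemma fails, there are $\delta_k\to0$, such polynomials $c_k$, and points $p_k$ in the hulls of $K^{+\delta_k}[c_k]$ with $s\in J^{+\delta_k}$ and $\|z\|\ge L$. Along a subsequence, $c_k\to c\ne0$ and $p_k\to p$. Then $|P(p)|\le\max_{K[c]}|P|$ for every polynomial $P$, which contradicts the assumption. \hfill$\Box$

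\subsection{The curve}
In the rest of this section, $s_1,\ldots,s_N\in\bC$ are distinct points, $J\subset\bC$ is a finite set, and $i\mapsto j(i)$ is a map of $\{1,\ldots,N\}$ onto $J$. A fibre of a map is \emph{multiple} if it has more than one point.

\begin{lemma}\label{lemma-curve}
There is a polynomial immersion $\gamma\colon\bC\to\bC^2$ of degree at most $6N^2$, injective outside a finite set and with $\gamma_1$ non-constant, such that
\[
\gamma^{-1}(j,0)=\{s_i\colon j(i)=j\},\qquad j\in J,
\]
and $\gamma$ has no other multiple fibres over $J\times\bC$.
\end{lemma}

\noindent\emph{Proof.} Let $\gamma_1$ be the monic polynomial of degree $N$ with $\gamma_1(s_i)=j(i)$, and let $b\notin J$ be a regular value of $\gamma_1$. The set $\Sigma=\gamma_1^{-1}(J\cup\{b\})\cup\{\gamma_1'=0\}$ has at most $3N^2$ points. By Hermite interpolation, there is $\gamma_2$ of degree less than $6N^2$ which vanishes at the points $s_i$, takes distinct non-zero values at the other points of $\Sigma$, and has derivative $1$ on $\Sigma$.

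Only the injectivity remains to be checked. Consider the product of the differences $\gamma_2(s)-\gamma_2(s')$ over the ordered pairs of different roots of $\gamma_1-a$. It is a polynomial in $a$, and it does not vanish at $b$. So $\gamma$ is injective on all but finitely many fibres of $\gamma_1$. \hfill$\Box$

\subsection{Main Lemma}

\begin{lemma}\label{lemma-main}
Let $K\subset\bC^{d+2}$ be $(\{s_1,\ldots,s_N\},L,36N^4)$-confined. Let $t_1,\ldots,t_N\in\bC^d$ be such that, for each $j\in J$, the cubes $t_i+Q(L)$ with $j(i)=j$ are separated. Then there are polynomial maps $\gamma,\nu\colon\bC\to\bC^2$ and $h\colon\bC\to\bC^d$ with
\[
\gamma(s_i)=(j(i),0),\qquad h(s_i)=t_i,\qquad\det(\gamma',\nu)\equiv1,
\]
such that the maps $\Psi_\e\colon\bC^{d+3}\to\bC^d\times\bC^2$,
\[
\Psi_\e(z,s,w,u)=(x,y)=\bigl(z+h(s),\ \gamma(s)+\e w\,\nu(s)+\e u\,\gamma'(s)\bigr),
\]
have the following properties.

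\smallskip\noindent{\rm (i)} Let $R>0$. For all small $\e>0$, there is a function $\sigma(x,y)$, holomorphic near the hull of $\Psi_\e(K\times R\bD)$ and locally independent of $x$, such that $\sigma(\Psi_\e(z,s,w,0))=s$ for $(z,s,w)$ near $K$.

\smallskip\noindent{\rm (ii)} Let $P\subset Q(W)\times\bC^3$ be compact, let $L'\ge W+1+\max_i\|t_i\|$, and let $m\ge1$. For all small $\e>0$, the set
\[
\Psi_\e(P)\cup\bigl(Q(L'-1)\times J\times\{0\}\bigr)
\]
is $(J,L',m)$-confined.
\end{lemma}

For the induction it is essential that $m$ in (ii) is arbitrary, and that $h$ depends neither on $m$ nor on $\e$.

\subsection{Proof of Lemma~\ref{lemma-main}}

\subsubsection{Choosing the maps}
Take $\gamma$ from Lemma~\ref{lemma-curve}. Since $\gamma_1'$ and $\gamma_2'$ have no common zeros, there is $\nu$ of degree at most $6N^2$ with $\det(\gamma',\nu)=1$. Let $q(y)$ be the irreducible polynomial that defines the curve $\gamma(\bC)$; its degree is at most $6N^2$. Put
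\[
c(s)=\dd q_{\gamma(s)}(\nu(s)).
\]
Then $\deg c\le36N^4$. Also $c\not\equiv0$, because $\dd q_{\gamma(s)}$ annihilates $\gamma'(s)$ and is non-zero at the smooth points of the curve. Uniformly on compact sets,
\begin{equation}\label{eq-q}
\e^{-1}q\bigl(\gamma(s)+\e w\,\nu(s)+\e u\,\gamma'(s)\bigr)=c(s)w+O(\e).
\end{equation}

Let $K\subset Q(W_0)\times\bC^2$, $W_0>0$. We choose $h$ by interpolation at finitely many points. We put $h(s_i)=t_i$, and $h=0$ at the other points of $\gamma_1^{-1}(J)$. On each multiple fibre of $\gamma$ that does not lie over $J\times\bC$, we let $h$ take distinct values in $3W_0\,\bZ^{2d}$.

\subsubsection{Proving property (i)}
Let $E$ be the hull of the set $\{(z+h(s),c(s)w,s)\colon(z,s,w)\in K\}$, in the space with coordinates $(x,\xi,s)$. It is the image of $\widehat{K[c]}$ under a polynomial automorphism. Hence $E_s\subset(h(s)+Q(W_0))\times\bC$ for all $s$. Since $K$ is confined, we also have $E_{s_i}\subset(t_i+Q(L))\times\bC$.

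So, as $s$ runs over any multiple fibre of $\gamma$, the polynomially convex slices $E_s$ lie over separated cubes. They are disjoint, and by (H2) their union is polynomially convex. It follows that the map $f(x,\xi,s)=(x,\xi,\gamma(s))$ is injective on $E$ and, by Lemma~\ref{lemma-hull}, that $f(E)$ is polynomially convex.

The map
\[
\tilde f(x,\xi,s,\eta)=(x,\xi,\gamma(s)+\eta\,\nu(s))
\]
has Jacobian $1$ when $\eta=0$, and is injective on the compact set $E\times\{0\}$. Therefore it is biholomorphic on a neighbourhood $U$ of that set. Let $\tilde\sigma(x,\xi,y)$ be the $s$-component of the inverse map. Locally it is a function of $y$ alone. Choose a polynomially convex compact neighbourhood $H\subset\tilde f(U)$ of $f(E)$.

Put $G_\e(x,y)=(x,q(y)/\e,y)$. By~\eqref{eq-q}, for small $\e$ this polynomial map sends $\Psi_\e(K\times R\bD)$ into $H$. Hence it sends the hull of that set into $H$ as well. So $\sigma=\tilde\sigma\circ G_\e$ is holomorphic near the hull, and is locally independent of $x$.

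Finally, if $(x,y)=\Psi_\e(z,s,w,0)$, then $G_\e(x,y)=\tilde f(x,q(y)/\e,s,\e w)$. For small $\e$ and $(z,s,w)$ near $K$, the argument of $\tilde f$ lies in $U$, again by~\eqref{eq-q}. Thus $\sigma(x,y)=s$.

\subsubsection{Proving property (ii)}
Suppose that $|s|\le R$ on $P$. The set $E'=\{(x,s)\colon|s|\le R,\ x-h(s)\in Q(W)\}$ is polynomially convex. Put
\[
Y=Q(L'-1)\times J\times\{0\},\qquad Z=\{(x,\gamma(s))\colon(x,s)\in E'\}\cup Y .
\]
For any non-zero polynomial $b$, the set $Z[b]$ has the same form as $Z$, with $\gamma$ replaced by $(\gamma_1,b(\gamma_1)\gamma_2)$. This map is again injective outside a finite set.

On $\gamma_1^{-1}(J)$, the map $h$ takes only the values $t_i$ and $0$. So the slices of $Z[b]$ over $J\times\bC$ lie in the convex set $Q(L'-1)$. By Lemma~\ref{lemma-hull}, the same holds for its hull. Thus $Z$ is $(J,L',m)$-confined. By Lemma~\ref{lemma-stable}, so is $Z^{+\delta}$ for some $\delta>0$, and this set contains $\Psi_\e(P)\cup Y$ when $\e$ is small. \hfill$\Box$

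\section{A universal system of cubes}

Here we encode all free actions by one sequence of finite sets. Moving the cubes by summable amounts in order to get finitely many configurations is a device known from Rudolph's work on tilings~\cite{Rudolph}. Cutting along a grid in order to get polynomial convexity was used in~\cite{GW}.

\subsection{Types and entries}
By a theorem of Varadarajan~\cite{Var}, there is a compact metric space $\mathcal Y$ with a continuous action of $\bC^d$, into which every Borel action of $\bC^d$ on a standard Borel space has an equivariant Borel injection. For each $L\ge1$, fix a finite Borel partition $\mathcal P(L)$ of $\mathcal Y$ such that $\dist(ty,ty')\le1/L$ whenever $t\in Q(L)$ and $y,y'$ lie in the same atom.

Let $(L_k)$ and $(W_k)$ be any sequences with
\begin{equation}\label{eq-scales}
L_1=10,\qquad W_k\ge L_k,\qquad L_{k+1}=2^{k+1}W_k .
\end{equation}
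We define finite sets $\cT_k$ of \emph{types}. A type in $\cT_1$ is an atom of $\mathcal P(L_1)$. A type $\tau'\in\cT_{k+1}$ consists of
\begin{itemize}
\item an atom of $\mathcal P(L_{k+1})$, called its \emph{label};
\item a non-empty set of pairs $(t,\tau)$, with $t\in2^{-k}\bZ^{2d}\cap Q(L_{k+1}-W_k-1)$ and $\tau\in\cT_k$, such that the corresponding cubes $t+Q(L_k)$ are separated.
\end{itemize}
If $(t,\tau)$ is one of the pairs of $\tau'$, we call $(t,\tau,\tau')$ an \emph{entry of level $k$}. Let $N_k$ be the number of such entries. Note that $L_{k+1}$, $\cT_{k+1}$ and $N_k$ are determined by $W_1,\ldots,W_k$.

\begin{lemma}\label{lemma-code}
For every free probability-preserving action of $\bC^d$ on $(\Omega,\mathbb P)$, there are an invariant Borel set $\Omega_0$ of full measure and Borel maps $z_k\colon\Omega_0\to\bC^d$, $\tau_k\colon\Omega_0\to\cT_k$ with the following properties.

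\smallskip\noindent{\rm (i)} For each $\omega$ and all large $k$, $\|z_k\|\le L_k-2$, and $(z_{k+1}-z_k,\tau_k,\tau_{k+1})$ is an entry of level $k$.

\smallskip\noindent{\rm (ii)} For each $\omega$, each $t$ and all large $k$, $z_k(t\omega)=z_k(\omega)+t$ and $\tau_k(t\omega)=\tau_k(\omega)$.

\smallskip\noindent{\rm (iii)} If $\tau_k(\omega)=\tau_k(\omega')$ for all large $k$ and $z_k(\omega)-z_k(\omega')\to0$, then $\omega=\omega'$.
\end{lemma}

\subsection{Proof of Lemma~\ref{lemma-code}}

\subsubsection{Centers and their types}
We regard $\Omega$ as a subset of $\mathcal Y$, and put $\ell_k=L_k+1$. By the Rokhlin lemma for $\mathbb R^{2d}$-actions~\cite{Lind}, there is a Borel set $B_k$ such that the map $(\xi,b)\mapsto\xi b$ is injective on $Q(4^k\ell_k)\times B_k$ and its image has measure greater than $1-2^{-k}$. On this image, $\xi$ is uniformly distributed. We call the sets $Q(4^k\ell_k)b$, $b\in B_k$, \emph{blocks}.

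Split each block into translates of $Q(\ell_k)$, and let $C_k\subset\Omega$ be the set of their centers. The sets $Q(L_k)c$, $c\in C_k$, are disjoint. We call the cubes $a+Q(2^k\ell_k-1)$, $a\in2^{k+1}\ell_k\bZ^{2d}$, \emph{$k$-cells}.

Let $c'\in C_{k+1}$. A point $c=tc'\in C_k$ is a \emph{child} of $c'$ if $\|t\|\le L_{k+1}-2W_k$ and there is a $k$-cell $\Lambda\supset t+Q(\ell_k)$ such that $\Lambda c'$ lies in the block of $c$.

Children with the same cell lie in the same block, so their vectors $t$ lie in one coset of $2\ell_k\bZ^{2d}$. Thus their cubes $t+Q(L_k+\frac12)$ are separated. Any finite family of $k$-cells is separated too. By (H2), the cubes $t+Q(L_k+\frac12)$ of all children of $c'$ are separated. Let $[t]_k$ be the result of rounding the coordinates of $t$ down to $2^{-k}\bZ$. By (H2) again, the smaller cubes $[t]_k+Q(L_k)$ are separated.

We assign types to the centers inductively. The type of $c\in C_1$ is the atom that contains it. The type $\tau(c')$ of $c'\in C_{k+1}$ has as its label the atom containing $c'$, and as its pairs $([t]_k,\tau(c))$, where $c=tc'$ runs over the children of $c'$. If there are no children, we take a fixed type with that label. These assignments are Borel, by the Luzin--Novikov theorem.

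\subsubsection{The set $\Omega_0$}
Let $\Omega_0$ consist of the points $\omega$ such that, for all large $k$,
\[
\omega=\zeta_kc_k,\qquad c_k\in C_k,\qquad c_k\text{ is a child of }c_{k+1},
\]
and $L_k-\|\zeta_k\|\to+\infty$. This set is Borel and invariant.

To see that it has full measure, consider, for $k\ge2$, the event that $\omega=\xi b=\zeta_kc_k$ with $b\in B_k$, $c_k\in C_k$, and
\[
\|\xi\|\le(4^k-2^{k+1})\ell_k,\qquad\|\zeta_k\|\le L_k-3W_{k-1},\qquad\zeta_k+Q(2\ell_{k-1})\text{ lies in a }(k-1)\text{-cell}.
\]
By~\eqref{eq-scales} and the uniform distribution of $\xi$, its probability is $1-O(2^{-k})$. So almost surely it occurs for all large $k$.

Suppose that it occurs for $k$ and $k+1$. Then $c_k=tc_{k+1}$, where $t=\zeta_{k+1}-\zeta_k$ and $\|t\|\le L_{k+1}-2W_k$. The cube $t+Q(\ell_k)$ lies in $\zeta_{k+1}+Q(2\ell_k)$, hence in a $k$-cell $\Lambda$. The set $\Lambda c_{k+1}\subset Q(2^{k+1}\ell_k)\omega$ lies in the block of $c_k$. Thus $c_k$ is a child of $c_{k+1}$.

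\subsubsection{The code}
For $\omega\in\Omega_0$ and large $k$, put $v_k=\zeta_{k+1}-\zeta_k$ and
\[
z_k(\omega)=\zeta_k+\sum_{j\ge k}(v_j-[v_j]_j),\qquad\tau_k(\omega)=\tau(c_k).
\]
For the finitely many remaining $k$, assign fixed values. Then $z_k-\zeta_k\to0$ and $z_{k+1}-z_k=[v_k]_k$, which gives (i). When $\omega$ is replaced by $t\omega$, for large $k$ the center $c_k$ stays the same and $\zeta_k$ increases by $t$. This gives (ii).

Under the assumptions of (iii), the centers $c_k$ and $c_k'$ lie in the same atom of $\mathcal P(L_k)$. Therefore
\[
\dist\bigl(\omega,(\zeta_k-\zeta_k')\omega'\bigr)=\dist(\zeta_kc_k,\zeta_kc_k')\le1/L_k .
\]
Since $\zeta_k-\zeta_k'\to0$, we get $\omega=\omega'$. \hfill$\Box$

\section{Proof of Theorems~1A and~1B}

The numbers $W_k$ will be chosen during the constructions, independently of the action to be embedded. We identify $\cT_k$ with $\{1,\ldots,|\cT_k|\}\subset\bC$ and put
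\[
S_k=Q(L_k-1)\times\cT_k\times\{0\}\subset\bC^{d+2}.
\]
At step $k$, we list the entries of level $k$ as $(t_i,\tau(i),j(i))$, $1\le i\le N_k$. The map $i\mapsto j(i)$ is onto $\cT_{k+1}$. By $\theta_t$ we denote the translation by $t$ in the first $d$ coordinates; the maps $\Psi_\e$ commute with it.

\subsection{Proof of Theorem~1A}

\subsubsection{The induction hypothesis}
We construct polynomial automorphisms $\Phi_k$ of $\bC^{d+3}$, starting from $\Phi_1={\rm id}$. Put
\[
\phi^k_t=\Phi_k^{-1}\circ\theta_t\circ\Phi_k,\qquad e_k(z,\tau)=\Phi_k^{-1}(z,\tau,0,0),\qquad
W_k=L_k+k+1+\max_{\bB_{k+1}}\|z\circ\Phi_k\| .
\]
Let ${\rm pr}$ be the projection that forgets the last coordinate. We require that
\begin{equation}\label{eq-hyp}
K_k={\rm pr}\bigl(\theta_{Q(k)}\Phi_k(\bB_k)\bigr)\cup S_k\quad\text{is $(\cT_k,L_k,36N_k^4)$-confined.}
\end{equation}
For $k=1$ this holds, since $K_1\subset Q(9)\times\bC^2$.

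Given $\Phi_k$, choose $0<\delta_k\le\frac12\delta_{k-1}$ (with $\delta_0=1$) so small that
\begin{align}
|\phi_t^k(p)-p|&>2\delta_k&&\text{if }p\in\bB_k,\ 1/k\le\|t\|\le k,\label{eq-free}\\
|e_k(z,\tau)-e_k(z',\tau')|&>4\delta_k&&\text{if }\tau\ne\tau'\text{ or }\|z-z'\|\ge1/k,\label{eq-sep}
\end{align}
where $z,z'\in Q(L_k-1)$ and $\tau,\tau'\in\cT_k$. We will find $\Phi_{k+1}$ that satisfies~\eqref{eq-hyp} and
\begin{align}
|\phi_t^{k+1}(p)-\phi_t^k(p)|&\le\delta_k&&\text{for }p\in\bB_k,\ t\in Q(k),\label{eq-close1}\\
|e_{k+1}(z+t_i,j(i))-e_k(z,\tau(i))|&\le\delta_k&&\text{for }z\in Q(L_k-1),\ 1\le i\le N_k.\label{eq-close2}
\end{align}

\subsubsection{The induction step}
By Lemma~\ref{lemma-stable}, the set $K=K_k^{+\delta}$ is $(\cT_k^{+\delta},L_k,36N_k^4)$-confined for some $\delta>0$. Choose distinct points $s_i$, with $|s_i-\tau(i)|<\delta$ so small that
\begin{equation}\label{eq-si}
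|\Phi_k^{-1}(z,s_i,0,0)-e_k(z,\tau(i))|\le\delta_k/2,\qquad z\in Q(L_k-1).
\end{equation}
Lemma~\ref{lemma-main}, with $J=\cT_{k+1}$ and $L=L_k$, provides $\gamma$, $\nu$ and $h$.

The first $d$ components of $\Phi_{k+1}$ will be $(z+h(s))\circ\Phi_k$, whatever the remaining choices are. \emph{So $W_{k+1}$, and with it $N_{k+1}$, is known before $\e$ is chosen.} Now fix $\e$ so small that both conclusions of Lemma~\ref{lemma-main} hold, with
\[
R=\max_{\bB_k}|\Phi_k|,\qquad P=\theta_{Q(k+1)}\Phi_k(\bB_{k+1}),\qquad W=W_k,\qquad L'=L_{k+1},\qquad m=36N_{k+1}^4 .
\]

Since $\det(\gamma',\nu)=1$, the map $(z,s,w,u)\mapsto(\Psi_\e(z,s,w,u),s)=(x,y,s)$ is a polynomial automorphism that commutes with $\theta_t$. Let $\Theta$ be $\Phi_k$ followed by this map. By (H1), there is a polynomial $a(x,y)$ as close to $\sigma$ on $\Psi_\e(K\times R\bD)$ as we wish. Let $\Phi_{k+1}$ be $\Theta$ followed by the shear
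\[
(x,y,s)\mapsto(x,y,s-a(x,y)).
\]
Then $K_{k+1}=\Psi_\e(P)\cup S_{k+1}$. So~\eqref{eq-hyp} holds for $k+1$, for any choice of $a$.

Let $p\in\bB_k$, $\Theta(p)=(x,y,s)$ and $t\in Q(k)$. Then
\[
\phi_t^k(p)=\Theta^{-1}(x+t,y,s),\qquad
\phi_t^{k+1}(p)=\Theta^{-1}\bigl(x+t,\,y,\,s+a(x+t,y)-a(x,y)\bigr).
\]
The segment from $(x,y)$ to $(x+t,y)$ lies in $\Psi_\e(K\times R\bD)$, so $\sigma(x+t,y)=\sigma(x,y)$. Hence~\eqref{eq-close1} holds if $a$ is close enough to $\sigma$.

Next, let $z\in Q(L_k-1)$ and $y_i=(j(i),0)$. Then
\[
\Phi_k^{-1}(z,s_i,0,0)=\Theta^{-1}(z+t_i,y_i,s_i),\qquad
e_{k+1}(z+t_i,j(i))=\Theta^{-1}\bigl(z+t_i,y_i,a(z+t_i,y_i)\bigr).
\]
Since $(z,s_i,0)\in K$, we have $\sigma(z+t_i,y_i)=s_i$. Together with~\eqref{eq-si}, this gives~\eqref{eq-close2} if $a$ is close enough to $\sigma$. The step is complete.

\subsubsection{Passing to the limit}
By~\eqref{eq-close1}, the maps $(t,p)\mapsto\phi_t^k(p)$ converge locally uniformly to a holomorphic map $\phi_t(p)$. The identities $\phi_0={\rm id}$ and $\phi_{t+t'}=\phi_t\circ\phi_{t'}$ pass to the limit, so $\phi$ is an action. It is free by~\eqref{eq-free}, since $\sum_{j\ge k}\delta_j\le2\delta_k$. A polynomial automorphism has constant Jacobian, so all $\phi_t^k$, and hence all $\phi_t$, have Jacobian $1$.

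Take any free probability-preserving action and its code from Lemma~\ref{lemma-code}. Put $\pi_k(\omega)=e_k(z_k(\omega),\tau_k(\omega))$. By property (i) and~\eqref{eq-close2}, the limit $\pi(\omega)=\lim\pi_k(\omega)$ exists, and $|\pi(\omega)-\pi_k(\omega)|\le2\delta_k$ for large $k$. The map $\pi$ is Borel.

By (ii), $\pi_k(t\omega)=\phi_t^k(\pi_k(\omega))$ for large $k$, and in the limit $\pi(t\omega)=\phi_t(\pi(\omega))$. Finally, if $\pi(\omega)=\pi(\omega')$, then $|\pi_k(\omega)-\pi_k(\omega')|\le4\delta_k$ for large $k$. By~\eqref{eq-sep} and (iii), $\omega=\omega'$. \hfill$\Box$

\subsection{Proof of Theorem~1B}
Now we put $u=0$ and use the foldings as transition maps between charts.

\subsubsection{The charts}
We construct polynomially convex compact sets $K_k\subset Q(W_k-k)\times\bC^2$ that are $(\cT_k,L_k,36N_k^4)$-confined. Along with them we choose disjoint closed balls $\Delta_k(\tau)\subset\bC^2$ centered at the points $(\tau,0)$, $\tau\in\cT_k$, such that
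\[
Q(L_k-1)\times\Delta_k(\tau)\subset U_k=\inter K_k .
\]
We start with $W_1=11$ and with the product $K_1$ of $Q(9.5)$ and a large bidisk.

Given $K_k$, choose distinct points $s_i$ so close to $\tau(i)$ that $(s_i,0)\in\inter\Delta_k(\tau(i))$ and that Lemma~\ref{lemma-main} applies to $K_k$. This is possible by Lemma~\ref{lemma-stable}. We get $\gamma$, $\nu$ and $h=h_k$. Take $R$ such that $K_k\subset\bC^d\times(R\bD)^2$, and put
\[
P=Q(W_k)\times(R\bD)^2\times\{0\},\qquad W_{k+1}=L_{k+1}+W_k+k+2+\max_{R\bD}\|h_k\| .
\]
This determines $N_{k+1}$. Fix $\e$ so that both conclusions of Lemma~\ref{lemma-main} hold with these $R$ and $P$, and with $W=W_k$, $L'=L_{k+1}$, $m=36N_{k+1}^4$. Let $K_{k+1}$ be the hull of $(\Psi_\e(P)\cup S_{k+1})^{+\delta}$. For small $\delta$ it is confined, and lies in $Q(W_{k+1}-k-1)\times\bC^2$. Write
\[
\psi_k(z,s,w)=\Psi_\e(z,s,w,0)=(z+h_k(s),\,g_k(s,w)).
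\]

The map $g_k$ is locally biholomorphic at $(s_i,0)$. Let $\beta_i$ be the branch of its inverse that sends $(j(i),0)$ to $(s_i,0)$. We choose the balls of level $k+1$ so small that, in addition to the requirement above,
\begin{itemize}
\item the sets $\beta_i(\Delta_{k+1}(j(i)))$ are disjoint, the $i$th of them lies in $\Delta_k(\tau(i))$, and $\|h_k(s)-t_i\|\le2^{-k}$ on it;
\item these sets, and their images under all successive compositions of the inverse branches of the previous levels, have diameter at most $1/k$.
\end{itemize}

\subsubsection{The manifold and the action}
The map
\[
\Lambda(x,y)=\bigl(x-h_k(\sigma),\ \sigma,\ \e^{-1}\det(\gamma'(\sigma),y-\gamma(\sigma))\bigr)
\]
is holomorphic near the hull $H$ of $\psi_k(K_k)$, and $\Lambda\circ\psi_k={\rm id}$ near $K_k$. So $\psi_k$ is biholomorphic near $K_k$. By (H1), the modulus of any function holomorphic near $H$ attains its maximum over $H$ on $\psi_k(K_k)$. Applying this to polynomials in $\Lambda$, we get $\Lambda(H)\subset K_k$. Applying it to the components of $\psi_k\circ\Lambda-{\rm id}$, we get $\psi_k\circ\Lambda={\rm id}$ on $H$. Thus $\psi_k(K_k)=H$ is polynomially convex.

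Let $X$ be the direct limit of the open embeddings $\psi_k\colon U_k\to U_{k+1}$. A point of $X$ is a sequence $p_k\in U_k$, defined for large $k$, with $p_{k+1}=\psi_k(p_k)$. The interior of a polynomially convex compact set is Stein, and polynomials are dense in its holomorphic functions. So each $U_k$ is Stein, and $\psi_k(U_k)=\inter\psi_k(K_k)$ is Runge in $U_{k+1}$. An increasing union of Stein open sets, each of which is Runge in the next, is Stein~\cite{Stein}. Hence $X$ is Stein. It is connected, because $\psi_k(U_k)$ lies in the connected subset $\Psi_\e(P)$ of $U_{k+1}$.

We have $\theta_t\psi_k(K_k)\subset U_{k+1}$ for $t\in Q(k)$, and the maps $\psi_k$ commute with $\theta_t$. Therefore $\phi_t((p_k))=(\theta_tp_k)$ defines a free holomorphic action of $\bC^d$ on $X$.

\subsubsection{The embedding}
Take a code from Lemma~\ref{lemma-code} and a point $\omega\in\Omega_0$. For large $k$, let $\beta^k$ be the inverse branch that belongs to the entry $(z_{k+1}-z_k,\tau_k,\tau_{k+1})$. By the choice of the balls, there is a unique sequence $y_k\in\Delta_k(\tau_k)$ with $y_k=\beta^k(y_{k+1})$. Regarding $h_j$ as a function on $\bC^2$ that depends only on the first coordinate, put
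\[
x_k=z_k-\sum_{j\ge k}\bigl(h_j(y_j)-(z_{j+1}-z_j)\bigr).
\]
Then $\|x_k-z_k\|\le2^{1-k}$ and $x_{k+1}=x_k+h_k(y_k)$. So $(x_k,y_k)\in U_k$ and $\psi_k(x_k,y_k)=(x_{k+1},y_{k+1})$. This sequence defines a point $\pi(\omega)\in X$.

The map $\pi$ is Borel, and it is equivariant by property (ii) of the code. If $\pi(\omega)=\pi(\omega')$, then the two sequences $(x_k,y_k)$ coincide for large $k$. Hence $\tau_k(\omega)=\tau_k(\omega')$ for large $k$ and $z_k(\omega)-z_k(\omega')\to0$. By (iii), $\omega=\omega'$. \hfill$\Box$

\end{document}
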